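\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,titlesec}
\titleformat{\section}{\centering\scshape}{\thesection.}{0.8em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{0.5em}{}[.]
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\vN}{\mathcal N}
\newcommand{\Cc}{\mathcal C}
\newcommand{\bt}{b^{(2)}}
\newcommand{\rt}{\rho^{(2)}}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\title{\large\textbf{GROUPS OF TYPE $F_\infty$ WITH\\ TRANSCENDENTAL $\ell^2$-BETTI NUMBERS}}
\author{Claude}
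\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that finiteness properties do not force the $\ell^2$-Betti numbers of a group to be rational. This settles a question of Grabowski, in the form given by Fournier-Facio and Sauer. For every $n\ge2$:
\begin{itemize}
\item There is a group of type $F_\infty$ whose $n$-th $\ell^2$-Betti number is not computable. This number is a value of the Green series of a random walk, and computing it would solve an undecidable Word Problem. The method also applies to the $\ell^2$-torsion.
\item An explicit transcendental value is attained by a group of type $F_\infty$ with decidable Word Problem, and by a residually finite group of type $F_{n+1}$.
\end{itemize}
Both results use a construction which turns the kernel dimension of any matrix over a rational group ring into an $\ell^2$-Betti number of a group.
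\end{abstract}

Let $G$ be a countable group and $\vN G$ its von Neumann algebra. The \emph{$\ell^2$-Betti numbers of $G$} are
\[ \bt_n(G)=\dim_{\vN G}H_n(G;\vN G). \]
The group has \emph{type $F_m$} if it has a classifying space with finite $m$-skeleton, and \emph{type $F_\infty$} if this holds for all $m$. Type $F_m$ implies its homological versions $FP_m$ and $FP_m(\Q)$.

One should distinguish the numbers $\bt_n(G)$ from the numbers \emph{arising from $G$}, that is, the elements of
\[ \Cc(G)=\{\dim_{\vN G}\ker M \mid M\colon(\ell^2G)^k\to(\ell^2G)^l\text{ is given by a matrix over }\Q G\}. \]
These describe the $\ell^2$-Betti numbers of all free cocompact $G$-complexes, contractible or not. Atiyah \cite{Ati76} asked whether they can be irrational. Austin \cite{Aus13} showed that they can, and finitely presented examples followed \cite{Gra14,LW13,PSZ15}. Grabowski pointed out that the groups in the known examples have $\bt_n(G)=0$ for all $n$, and asked whether the $\ell^2$-Betti numbers \emph{of} a group are rational \cite[Question 4]{Gra14}.

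Without finiteness assumptions they need not be \cite{CG86}. Among finitely generated groups, a construction of Gaboriau \cite[Proposition VI.16]{Gab00} leads to uncountably many values of $\bt_1$, and Fournier-Facio and Sauer \cite{FFS26} realize every positive real as $\bt_2$ of a simple lacunary hyperbolic Kazhdan group. The problem changes under the hypothesis $FP_{n+1}(\Q)$, which makes $\bt_n(G)$ the kernel dimension of one finite matrix. Fournier-Facio and Sauer single out the existence of a group of type $FP_{n+1}(\Q)$ with irrational $\bt_n$ as the main open question on this topic. We prove that such groups exist.

\begin{mainthm}\label{thm:A}
For every $n\ge2$, there is a group $G$ of type $F_\infty$ such that $\bt_n(G)$ is not computable. In particular, $\bt_n(G)$ is transcendental.
\end{mainthm}

The strategy comes from the work of Bodart and Osin on spectral radii \cite{BO24}. Suppose that a parameter of marked groups can be effectively approximated from below and strictly increases in proper quotients. Then its value on a finitely presented group with undecidable Word Problem is not computable. We apply this to the Green series, and then exhibit its value as an $\ell^2$-Betti number of a larger group. In Section \ref{sec:torsion}, the same strategy gives a finite aspherical complex with non-computable $\ell^2$-torsion. The case $n=1$ remains open.

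Running the construction on $\Z^2$ gives tamer groups and an explicit value.

\begin{mainthm}\label{thm:B}
Let $n\ge 2$. The transcendental number
\[ \kappa=\sum_{j\ge0}\binom{2j}{j}^2 64^{-j}=1.07318\ldots \]
is the $n$-th $\ell^2$-Betti number of a group of type $F_\infty$ with decidable Word Problem. For every finite $m$, it is also that of a residually finite group of type $F_m$.
\end{mainthm}

In both theorems, the passage from matrices to groups is provided by a general statement.

\begin{mainthm}\label{thm:C}
Let $H$ be a finitely generated group, $\beta\in\Cc(H)$ and $n\ge2$. There is a group $G$, with a classifying space obtained from one of $H\times\Z$ by attaching finitely many cells, such that
\[ \bt_n(G)=\bt_{n+1}(G)=\beta\qquad\text{and}\qquad \bt_k(G)=0\quad\text{for }k\ne n,n+1. \]
Each of the following properties passes from $H$ to $G$: type $F_m$ and type $FP_m$ \textup{(}for $m\le\infty$\textup{)}, residual finiteness, and decidability of the Word Problem.
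\end{mainthm}

The group $G$ is a graph-wreath product, in the terminology of Kropholler and Martino \cite{KM16}, who studied the finiteness properties of such groups. Our computation of its $\ell^2$-Betti numbers is an equivariant version of the one made by Davis and Leary \cite{DL03} for Artin groups.

Together with two recent embedding theorems \cite{BM26,OAI26}, Theorem \ref{thm:C} identifies all possible values. These two preprints are used only for the next statement.

\begin{maincor}\label{cor:D}
Let $n\ge2$.
\begin{itemize}
\item[\textup{(a)}] Every non-negative real is the $n$-th $\ell^2$-Betti number of a group of type $FP_\infty$.
\item[\textup{(b)}] The $n$-th $\ell^2$-Betti numbers of groups of type $F_\infty$ are exactly the numbers arising from finitely presented groups. They include all non-negative computable reals.
\end{itemize}
\end{maincor}

\textbf{Conventions.} Our reference for $\ell^2$-invariants is \cite{Luc02}. We freely use that von Neumann dimension is additive and is preserved by induction to an overgroup \cite[Theorems 6.7 and 6.29]{Luc02}. In particular $\Cc(H)\subseteq\Cc(H')$ whenever $H\le H'$. The canonical trace is denoted by $\tau$.

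\section{The Green series}\label{sec:green}

Let $Q$ be a group with a finite symmetric generating multiset $S$. We write $\bar w\in Q$ for the value of a word $w\in S^*$, and call $w$ a \emph{relation} if $\bar w=1$. The return probabilities and the \emph{Green series} of the simple random walk are
\[ p_{Q,S}(m)=\frac{\#\{w\in S^m\mid\bar w=1\}}{|S|^m},\qquad \Gamma_{Q,S}(z)=\sum_{m\ge0}p_{Q,S}(m)\,z^m. \]

\subsection{Non-computable values}
A real number is \emph{computable} if an algorithm approximates it by rationals to any requested precision. Real algebraic numbers are computable. The next proposition adapts \cite[Theorem 2.1]{BO24}. Here strict monotonicity is elementary, so Kesten's theorem is not needed.

\begin{prop}\label{prop:noncomp}
Let $(c_m)_{m\ge1}$ be a computable, summable sequence of positive rationals. If $Q$ is finitely presented and has undecidable Word Problem, then
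\[ \theta(Q)=\sum_{m\ge1}c_m\,p_{Q,S}(m) \]
is not computable. In particular, $\Gamma_{Q,S}(1/2)$ is not computable.
\end{prop}

\begin{proof}
Give each word of length $m\ge1$ the weight $c_m|S|^{-m}$, so that $\theta(Q)$ is the total weight of the non-empty relations of $Q$. For $w\in S^*$, let $Q_w$ be the quotient of $Q$ by the normal closure of $\bar w$, still marked by $S$.
\begin{itemize}
\item Given $w$, we can list the relations of $Q_w$ and add up their weights. This produces a sequence of rationals increasing to $\theta(Q_w)$.
\item If $\bar w=1$, then $\theta(Q_w)=\theta(Q)$. Otherwise $Q_w$ satisfies every relation of $Q$ as well as $w$, so $\theta(Q_w)>\theta(Q)$.
\end{itemize}
Assume that $\theta(Q)$ is computable. By the first point, the set $\{w\mid\theta(Q_w)>\theta(Q)\}$ is recursively enumerable. By the second, it is the complement of the set of relations of $Q$, which is recursively enumerable too. Hence the Word Problem of $Q$ is decidable, a contradiction.
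\end{proof}

\subsection{The Green series as a kernel dimension}
We use a lamplighter group as a source of random words, and write down linear equations which have a non-zero solution exactly when the word is a relation. The technique of splitting an operator into finite blocks according to the lamp configuration is taken from \cite{DS02,LNW08,Aus13,Gra14}.

\begin{prop}\label{prop:green}
Suppose that $Q$ is torsion-free and $|S|=2^r$, and let $K=(\Z/2)^{r+1}$. Then
\[ \Gamma_{Q,S}(1/2)\in\Cc\bigl(Q\times(K\wr\Z)\bigr). \]
\end{prop}

\begin{proof}
The ring $\Q K$ contains $2|S|$ pairwise orthogonal projections of trace $1/(2|S|)$, one for each character of $K$. Choose half of them and index them as $(e_s)_{s\in S}$. Put $e=\sum_se_s$ and $f=1-e$, so that $\tau(f)=1/2$. We think of $e_s$ as the letter $s$ and of $f$ as a blank.

Let $t$ generate $\Z\le K\wr\Z$, and write $a^{(j)}=t^jat^{-j}$ for $a\in\Q K$. These elements commute with each other and with $Q$, and the trace is multiplicative on products with distinct superscripts. For $w=s_0\cdots s_{m-1}\in S^m$ with $m\ge0$, consider the projection
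\[ P_w=f^{(-1)}\,e_{s_0}^{(0)}\cdots e_{s_{m-1}}^{(m-1)}\,f^{(m)},\qquad \tau(P_w)=\tfrac14\,(2|S|)^{-m}. \]
For $0\le j\le m$, the projection $t^{-j}P_wt^j$ says that the last blank in a negative position is at $-j-1$, that the next blank is at $m-j$, and that $w$ is written between them. These projections are therefore pairwise orthogonal. Their traces add up to $\frac14\sum_m(m+1)2^{-m}=1$, so their sum is the identity. Writing $\mathcal H=\ell^2(Q\times(K\wr\Z))$, we obtain a unitary isomorphism of right Hilbert modules
\[ \mathcal H\longrightarrow\bigoplus_{w\in S^*}\bigoplus_{j=0}^{|w|}P_w\mathcal H,\qquad x\longmapsto (x_{w,j}),\quad x_{w,j}=P_wt^jx. \]

Let the following matrix act by left multiplication on columns $(x,y)^T\in\mathcal H^2$:
\[ M=\begin{pmatrix} e-\sum_{s\in S}\bar s\,e_st&0\\ 0&e-et\\ f&-f\\ f^{(-1)}&-f^{(-1)}\end{pmatrix}. \]
Fix $w=s_0\cdots s_{m-1}$ and $0\le j\le m$. Each of the products $P_wt^je_s$, $P_wt^jf$ and $P_wt^jf^{(-1)}$ equals $P_wt^j$ or $0$. The first is non-zero exactly when $j<m$ and $s=s_j$, the second when $j=m$, and the third when $j=0$. Multiplying the rows of $M$ on the left by $P_wt^j$, we find that $(x,y)^T\in\ker M$ if and only if, for every $w$,
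\begin{gather*}
x_{w,j}=\bar s_j\,x_{w,j+1}\quad\text{and}\quad y_{w,j}=y_{w,j+1}\qquad(0\le j<m),\\
x_{w,m}=y_{w,m}\quad\text{and}\quad x_{w,0}=y_{w,0}.
\end{gather*}
Thus $\ker M$ is the orthogonal sum, over all words $w$, of the solution spaces of these finite systems.

A solution of the system for $w$ is determined by $\xi=x_{w,m}\in P_w\mathcal H$, and the only constraint on $\xi$ is $\bar w\xi=\xi$. If $\bar w=1$, the solution space is isomorphic to $P_w\mathcal H$. If $\bar w\ne1$, then $\bar w$ has infinite order and fixes no non-zero square-summable function, so $\xi=0$. Consequently
\[ \dim\ker M=\sum_{\bar w=1}\tau(P_w)=\frac14\sum_{m\ge0}p_{Q,S}(m)\,2^{-m}. \]
The block sum of four copies of $M$ has the required kernel dimension.
\end{proof}

\section{From matrices to groups}\label{sec:transfer}

\subsection{Special chain maps}
By a \emph{finite complex over $\Z G$} we mean a bounded chain complex $D_*$ of finitely generated free left $\Z G$-modules with chosen bases. Its $\ell^2$-Betti numbers are the dimensions of the homology modules of $\vN G\otimes_{\Z G}D_*$. It is \emph{$\ell^2$-acyclic} if they all vanish.

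\begin{defi}
A chain map $\Phi\colon D_*\to D'_*$ of finite complexes over $\Z G$ is \emph{special} if each $\Phi_k$ is a square diagonal matrix whose diagonal entries are products of elements $g-1$, with $g\in G$ of infinite order.
\end{defi}

\begin{lemma}\label{lem:special}
The mapping cone of a special map $\Phi\colon D_*\to D'_*$ is $\ell^2$-acyclic. Hence $D_*$ and $D'_*$ have the same $\ell^2$-Betti numbers.
\end{lemma}

\begin{proof}
If $g$ has infinite order, right multiplication by $g-1$ is injective on $\ell^2G$, hence on $\vN G$. So $\vN G\otimes\Phi_k$ is injective, and its cokernel has dimension zero by additivity. The cone of $\Phi$ is filtered by the cones of the restrictions $D_{\le k}\to D'_{\le k}$. The successive quotients are the two-term complexes $\Phi_k\colon D_k\to D'_k$, which we have just shown to be $\ell^2$-acyclic. Both claims now follow from long exact sequences in homology.
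\end{proof}

For example, let $Z$ be a free cocompact $H$-CW-complex, and let $H\times\langle z\rangle\cong H\times\Z$ act on $Z\times\R$. The cellular chain complex of $Z\times\R$ is the cone of multiplication by $z-1$, which is a special map.

\subsection{Graph-wreath products}
Let a group $J$ act freely, cocompactly and simplicially on a flag complex $L$. No simplex is preserved by a non-trivial element, since its barycenter would be fixed. The simplicial chain complex $C_*(L)$, with $C_{-1}(L)=0$, is therefore a finite complex over $\Z J$. We denote its $\ell^2$-Betti numbers by $\bt_k(L;J)$. The group $J$ permutes the generators of the right-angled Artin group
\[ A_L=\langle\, v\in L^{(0)}\mid [v,v']=1\text{ whenever $v,v'$ are adjacent}\,\rangle, \]
and we form the semidirect product $G=A_L\rtimes J$.

\begin{prop}\label{prop:wreath}
Any classifying space $BJ$ extends to a classifying space $BG$ by attaching one $k$-cell for each orbit of $(k-1)$-simplices of $L$, for $k\ge1$. The relative chain complex $D_*=C_*(BG,BJ;\Z G)$ admits a special map
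\[ \Phi\colon D_*\longrightarrow\Z G\otimes_{\Z J}C_{*-1}(L). \]
If all $\ell^2$-Betti numbers of $J$ vanish, then $\bt_k(G)=\bt_{k-1}(L;J)$ for all $k\ge0$.
\end{prop}

\begin{proof}
Let $X$ be the universal cover of the Salvetti complex of $A_L$. Its vertex set is $A_L$. It has one $k$-cube for each pair $(a,\sigma)$, where $a\in A_L$ and $\sigma$ is a $(k-1)$-simplex of $L$. The vertices of this cube are the elements $a\prod_{v\in\sigma'}v$ for $\sigma'\subseteq\sigma$. The complex $X$ is contractible: this is proved in \cite{CD95} for finite $L$, and follows in general by taking a directed union over finite full subcomplexes.

The action of $A_L$ on $X$ extends to $G$ by $h\cdot(a,\sigma)=(hah^{-1},h\sigma)$ for $h\in J$. As a $G$-set, $X^{(0)}=G/J$. Since $ah$ sends $(1,\sigma)$ to $(a,h\sigma)$, the cubes of dimension $k\ge1$ are permuted freely, and their orbits correspond to the $J$-orbits of $(k-1)$-simplices. Thus $D_*=C_*(X,X^{(0)})$ has modules $D_k=\Z G\otimes_{\Z J}C_{k-1}(L)$. For $k\ge 2$ and $\sigma=[v_0,\dots,v_{k-1}]$, the cubical boundary is
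\[ \partial(g\otimes\sigma)=\sum_{i=0}^{k-1}(-1)^i\,g(v_i-1)\otimes\sigma_i, \]
where $\sigma_i$ is the face omitting $v_i$.

To obtain a free action, we replace each vertex of $X$ by a copy of the universal cover $EJ$ of $BJ$. The projection $E_0=G\times_JEJ\to X^{(0)}$ is a $G$-map and a (non-equivariant) homotopy equivalence. Suppose that $E_{k-1}\to X^{(k-1)}$ has these two properties. For one $k$-cube in each orbit, lift its attaching map up to homotopy to a cellular map into $E_{k-1}$, and attach a free orbit of $k$-cells along the lift. The map extends to the resulting complex $E_k\to X^{(k)}$, with the same two properties. After finitely many steps we reach a contractible free $G$-complex $E$ with $C_*(E,E_0)=D_*$. We take $BG=G\backslash E$.

The vertices of a simplex $\sigma$ commute, so we may define
\[ m_\sigma=\prod_{v\in\sigma}(v-1)\in\Z G\qquad\text{and}\qquad\Phi(g\otimes\sigma)=g\,m_\sigma\otimes\sigma. \]
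The map $\Phi$ is well defined because $hm_\sigma h^{-1}=m_{h\sigma}$ for $h\in J$. As $(v_i-1)m_{\sigma_i}=m_\sigma$, we have
\[ \Phi\bigl(\partial(g\otimes\sigma)\bigr)=\sum_i(-1)^i\,g(v_i-1)m_{\sigma_i}\otimes\sigma_i=g\,m_\sigma\otimes\sum_i(-1)^i\sigma_i, \]
which is the simplicial boundary of $\Phi(g\otimes\sigma)$. So $\Phi$ is a chain map. In a basis of orbit representatives it is diagonal with entries $m_\sigma$, so it is special.

By Lemma \ref{lem:special}, the $k$-th $\ell^2$-Betti number of $D_*$ is $\bt_{k-1}(L;J)$. The $\ell^2$-Betti numbers of the $G$-complex $E_0$ are those of $J$. If these vanish, the long exact sequence of $(E,E_0)$ gives the last claim.
\end{proof}

\subsection{The flag complex}
Proposition \ref{prop:wreath} places no restriction on the homotopy type of $L$. We can therefore use the standard realization of a matrix as a cellular boundary map.

\begin{lemma}\label{lem:flag}
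Let $H$ be finitely generated, $J=H\times\Z$, $M\in\mathrm M_d(\Z H)$ and $n\ge2$. There is a free cocompact $J$-CW-complex $Y$ such that
\[ C_*(Y)=C'_*\oplus\bigl(\Z J^d\xrightarrow{\ M\ }\Z J^d\bigr), \]
where $C'_*$ is the cone of a special map and the second summand lies in degrees $n$ and $n-1$. Moreover, $Y$ is equivariantly simple homotopy equivalent to an $n$-dimensional flag complex $L$ with a free cocompact simplicial $J$-action.
\end{lemma}

\begin{proof}
Let $Z$ be a connected regular cover of a finite rose with deck group $H$. Put $Y'=Z\times\R$ and $C'_*=C_*(Y')$. The group $J$ acts simply transitively on the vertices of $Y'$. Attach $d$ spheres of dimension $n-1$ at every vertex. They span a module $\Z J^d$ of cellular cycles.

Each row of $M$ is a finite integer combination of these spheres. Represent it by a map from $S^{n-1}$, joining the spheres involved to a base vertex by edge paths, and attach a free orbit of $n$-cells along this map. The edge paths contribute nothing to the cellular boundary. For $n\ge3$ this holds for dimension reasons, and for $n=2$ each path is traversed once in each direction. The resulting complex $Y$ has the stated chain complex.

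The finite complex $J\backslash Y$ is simple homotopy equivalent to a finite simplicial complex of the same dimension \cite[\S7]{Coh73}, which becomes flag after barycentric subdivision. Let $L$ be the corresponding $J$-cover. Pairwise adjacent vertices of $L$ project to the vertices of a simplex. By uniqueness of edge lifts, the lift of that simplex through one of them contains them all. Hence $L$ is flag.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Write $\beta=\dim\ker M$. Replacing $M$ by a positive integer multiple of $M^*M$, we may assume that $M$ is a self-adjoint square matrix over $\Z H$. Its kernel and cokernel then have dimension $\beta$, whether it acts on columns or on rows. Take $J=H\times\Z$ and $L$ from Lemma \ref{lem:flag}, and let $G=A_L\rtimes J$.

\emph{Betti numbers.} By Lemmas \ref{lem:special} and \ref{lem:flag}, the number $\bt_k(L;J)$ equals $\beta$ for $k\in\{n-1,n\}$ and vanishes otherwise. All $\ell^2$-Betti numbers of $J$ vanish, since $J$ has an infinite amenable normal subgroup \cite[Theorem 7.2]{Luc02}. Proposition \ref{prop:wreath} gives the announced values and the classifying space.

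\emph{Finiteness properties.} If $H$ has type $F_m$, so does $J$, and hence so does $G$, as only finitely many cells are added. If $H$ has type $FP_m$, so does the $\Z G$-module $\Z[G/J]=\Z G\otimes_{\Z J}\Z$. Since $X$ is contractible, the modules $D_k$ for $k\ge1$ form a finite free resolution of the kernel of $\Z[G/J]\to\Z$. Hence $G$ has type $FP_m$.

For the last two properties, recall that a finite set $T$ of vertices generates a subgroup $A_T\le A_L$ which is the right-angled Artin group on the induced subgraph. Finitely generated right-angled Artin groups are residually finite, and their Word Problem is decidable uniformly in the graph.

\emph{Residual finiteness.} Suppose that $H$, hence $J$, is residually finite. Elements of $G$ outside $A_L$ survive in $J$, so consider $1\ne a\in A_L$. Choose a finite set $T$ of vertices which meets every $J$-orbit and satisfies $a\in A_T$. Only finitely many $h\in J$ send a vertex of $T$ to within distance $1$ of $T$. Let $N$ be a finite index normal subgroup of $J$ containing no such $h$ except $1$. The finite graph $\Delta=N\backslash L^{(1)}$ has no loops, and the subgraph induced on $T$ embeds in it as an induced subgraph. So $a$ survives under the natural map $G\to A_\Delta\rtimes(J/N)$, whose target is residually finite.

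\emph{Word Problem.} The vertex set of $L$ is $J\times\{1,\dots,q\}$ for some $q$, and $(h,i)$ is adjacent to $(h',i')$ exactly when $h^{-1}h'$ lies in a finite set depending only on $i,i'$. The group $G$ is generated by $J$ and the vertices $(1,i)$. Any word in its generators can be rewritten as $ah$, where $a$ is a word in vertices and $h\in J$. A solution of the Word Problem in $H$ lets us test whether $h=1$ and compute the finite subgraph induced on the vertices occurring in $a$. We can then test whether $a=1$. \qed

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{Non-computable examples}
We need two known groups.

\begin{thm}[\cite{CM99}]\label{thm:CM}
Some group with a finite aspherical presentation complex has undecidable Word Problem.
\end{thm}

\begin{thm}[\cite{Bro87}]
Thompson's group $V$ has type $F_\infty$.
\end{thm}

The following embedding is well known.

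\begin{lemma}\label{lem:V}
For every finite group $K$, the group $V$ contains $K\wr\Z$.
\end{lemma}

\begin{proof}
View $V$ as the group of prefix replacement maps of $\{0,1\}^{\mathbb N}$. Define $t\in V$ by $0\omega\mapsto00\omega$, $10\omega\mapsto01\omega$ and $11\omega\mapsto1\omega$. The images $t^j(U)$ of the cylinder $U$ with prefix $01$ are pairwise disjoint for $j\in\Z$. Let $K$ act by permuting $|K|$ disjoint subcylinders of $U$ simply transitively. The conjugates $t^jKt^{-j}$ have disjoint supports and preserve $U$, whereas no non-trivial power of $t$ preserves $U$. Hence $\langle K,t\rangle\cong K\wr\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $Q$ be given by Theorem \ref{thm:CM}. It is torsion-free and has type $F_\infty$. Choose a finite symmetric generating multiset $S$, padded with copies of the identity so that $|S|$ is a power of $2$. By Proposition \ref{prop:green} and Lemma \ref{lem:V},
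\[ \Gamma_{Q,S}(1/2)\in\Cc(Q\times V). \]
As $Q\times V$ has type $F_\infty$, Theorem \ref{thm:C} provides a group $G$ of type $F_\infty$ with
\[ \bt_n(G)=\Gamma_{Q,S}(1/2). \]
By Proposition \ref{prop:noncomp}, this number is not computable.
\end{proof}

\begin{rem}
If only transcendence is wanted, one can also apply Theorem \ref{thm:C} to Grabowski's matrices over $\Z/2\wr\Z\le V$ \cite{Gra16}. The computability of numbers arising from finitely presented groups is discussed in \cite{Gra14,PSZ15,LU22}. The benefit of Proposition \ref{prop:green} is that $Q$ enters as a direct factor, so its finiteness properties are kept.
\end{rem}

\subsection{Prescribed values}
We now quote the two embedding theorems. Every countable group embeds in a group of type $FP_\infty$ \cite[Theorem D]{BM26}, and every finitely presented group embeds in a group of type $F_\infty$ \cite{OAI26}.

\begin{proof}[Proof of Corollary \ref{cor:D}]
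(a) Every real $\beta\ge0$ arises from a finitely generated group \cite{Gra14,PSZ15}. Embed this group in a group $H$ of type $FP_\infty$. Then $H$ is finitely generated and $\beta\in\Cc(H)$, so Theorem \ref{thm:C} applies.

(b) If $G$ has type $F_\infty$, it is finitely presented, and $\bt_n(G)$ is the kernel dimension of the $n$-th cellular Laplacian, a finite matrix over $\Z G$. Conversely, a number arising from a finitely presented group also arises from an overgroup of type $F_\infty$, and Theorem \ref{thm:C} applies again. Finally, every non-negative computable real has a computable binary expansion, and therefore arises from a finitely presented group \cite{Gra14}.
\end{proof}

\section{Extension to the $\ell^2$-torsion}\label{sec:torsion}

The groups above contain infinite torsion subgroups. For the $\ell^2$-torsion no lamplighter is needed, and the examples are torsion-free.

Let $\det$ denote the Fuglede--Kadison determinant, as defined in \cite[\S3.2]{Luc02}. A finite complex $D_*$ over $\Z G$ is \emph{$\det$-$\ell^2$-acyclic} if it is $\ell^2$-acyclic and all its differentials $\partial_k$ have positive determinant. In that case its \emph{$\ell^2$-torsion} is
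\[ \rt(D_*)=-\sum_k(-1)^k\log\det\partial_k. \]
Both notions are invariant under induction and simple homotopy equivalence. We also use the \emph{sum formula} \cite[Theorem 3.35]{Luc02}: given a short exact sequence of finite complexes compatible with the bases, if two terms are $\det$-$\ell^2$-acyclic then so is the third, and $\rt$ is additive.

\begin{lemma}\label{lem:specialtorsion}
The cone of a special map is $\det$-$\ell^2$-acyclic, with $\rt=0$.
\end{lemma}

\begin{proof}
If $g$ has infinite order, then $\det(g-1)$ is the Mahler measure of the polynomial $z-1$, which is $1$. The determinant is multiplicative for direct sums and for compositions of injective maps with dense image \cite[Theorem 3.14]{Luc02}. So $\det\Phi_k=1$ for all $k$. Now apply the sum formula to the filtration used in Lemma \ref{lem:special}.
\end{proof}

\begin{thm}
There is a finite aspherical $3$-dimensional complex whose universal cover is $\det$-$\ell^2$-acyclic and has non-computable $\ell^2$-torsion.
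\end{thm}

\begin{proof}
Take $(Q,S)$ as in the proof of Theorem \ref{thm:A}, and let $BQ$ be the finite aspherical presentation complex. Put
\[ \mu=\frac1{|S|}\sum_{s\in S}\bar s\qquad\text{and}\qquad M=2|S|\,(1-\mu/2)\in\Z Q. \]
The operator $\mu$ is self-adjoint of norm at most $1$, and $\tau(\mu^m)=p_{Q,S}(m)$. Hence $M$ is positive and invertible in $\vN Q$, and
\[ \log\det M=\tau(\log M)=\log(2|S|)-\sum_{m\ge1}\frac{p_{Q,S}(m)}{m\,2^m}. \]
This number is not computable, by Proposition \ref{prop:noncomp}.

Apply Lemma \ref{lem:flag} to $M$, with $H=Q$ and $n=2$. Then apply Proposition \ref{prop:wreath} with $BJ=BQ\times S^1$. The resulting complex $BG$ is finite, aspherical and $3$-dimensional. By Lemma \ref{lem:specialtorsion} and the sum formula, each of the following complexes is $\det$-$\ell^2$-acyclic.
\begin{itemize}
\item The complex $C_*(L)$, whose torsion is that of $C_*(Y)$, namely $-\log\det M$.
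\item The complex $D_*$. It has a special map to $\Z G\otimes_{\Z J}C_{*-1}(L)$, so its torsion is $\log\det M$.
\item The complex $C_*(BJ;\Z G)$. It is the cone of a special map, so its torsion is $0$.
\end{itemize}
The sum formula for the pair $(BG,BJ)$ shows that the universal cover of $BG$ is $\det$-$\ell^2$-acyclic, with torsion $\log\det M$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

\subsection{An elliptic integral}
Let $Q=\Z^2$ with its four standard generators. Then $p_{Q,S}(2j)=\binom{2j}{j}^216^{-j}$, and the odd return probabilities vanish. Therefore
\[ \Gamma_{Q,S}(1/2)=\kappa=\frac2\pi\int_0^1\frac{dx}{\sqrt{(1-x^2)(1-x^2/4)}}. \]
Schneider \cite{Sch37} proved that $\omega/\pi$ is transcendental whenever $\omega$ is a non-zero period of an elliptic integral of the first kind with algebraic coefficients. Four times the integral above is such a period, so $\kappa$ is transcendental.

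By Proposition \ref{prop:green}, we have $\kappa\in\Cc(\Z^2\times W)$ for every group $W$ containing $(\Z/2)^3\wr\Z$. The group $W=V$ has type $F_\infty$ and decidable Word Problem, so Theorem \ref{thm:C} gives the first assertion of Theorem \ref{thm:B}.

\subsection{Residually finite examples}
For the second assertion we replace $V$ by a soluble arithmetic group. We need the following case of a theorem of Bux.

\begin{thm}[\cite{Bux04}]
Let $\Sigma$ be a finite non-empty set of places of $\mathbb F_q(x)$, and $\mathcal O_\Sigma$ the ring of $\Sigma$-integers. The upper triangular subgroup of $\mathrm{SL}_2(\mathcal O_\Sigma)$ has type $F_{|\Sigma|-1}$.
\end{thm}

We may assume $m\ge1$. Let $W$ be this group for $q=8$ and a set $\Sigma$ of $m+1$ places containing $0$ and $\infty$. It has type $F_m$, and it is residually finite because it is finitely generated and linear. The matrices
\[ \begin{pmatrix}x&0\\0&x^{-1}\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&c\\0&1\end{pmatrix}\quad(c\in\mathbb F_8) \]
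generate a subgroup $\mathbb F_8[x^{\pm2}]\rtimes\Z\cong(\Z/2)^3\wr\Z$. Applying Theorem \ref{thm:C} to $H=\Z^2\times W$ completes the proof. \qed

\begin{rem}
For $m\ge n+1$, L\"uck's approximation theorem \cite{Luc94} applies to this residually finite group $G$. Along every descending chain of finite index normal subgroups $G_i$ with trivial intersection, the ratio $\dim H_n(G_i;\Q)/[G:G_i]$ tends to the transcendental limit $\kappa$.
\end{rem}

\section{Further remarks}

\subsection{Degree one}
Proposition \ref{prop:wreath} gives $\bt_1(G)=\bt_0(L;J)$ when the $\ell^2$-Betti numbers of $J$ vanish. This is a finite sum of reciprocals of orders of stabilizers of components of $L$, so it is rational. Our method therefore does not decide the following.

\begin{question}
Is the first $\ell^2$-Betti number of every finitely presented group rational?
\end{question}

By Poincar\'e duality and the Euler--Poincar\'e formula, this is equivalent to the rationality of all $\ell^2$-Betti numbers of universal covers of closed $4$-manifolds.

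\subsection{Euler characteristic}
In Theorem \ref{thm:C} the irrational values occur in two consecutive degrees and cancel in the alternating sum. Some cancellation is forced, because $BG$ differs from $BJ$ by finitely many cells.

\begin{question}
Can a group of type $F_\infty$ have exactly one non-zero $\ell^2$-Betti number, with irrational value?
\end{question}

\end{document}
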